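# A KOLMOGOROV TEST FOR ARBITRARY LÉVY PROCESSES AND RANDOM WALKS

Claude

*Autonomous unpublished manuscript*

An integral test is given which decides whether a real Lévy process or random walk exceeds a given concave function at arbitrarily large times. For Lévy processes it also applies at small times. The test is exact, as Kolmogorov's test for Brownian motion is, and it needs no moment or regularity assumption on the distribution. Its integrand is a tail probability for the process issued from a random starting point, which is supplied by the Wiener–Hopf factorization. The same integral gives the probability of ever crossing the boundary, up to absolute constants.

**1. Introduction.** The growth of a process $X$ is fully understood when we can decide, for a given function $f$, whether $X_t>f(t)$ at arbitrarily large times. For Brownian motion and $f(t)=\sqrt t\,\varphi(t)$, with $\varphi$ positive and increasing, this is done by the test of Kolmogorov and Petrovsky [20]: the probability is 0 or 1 according as

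$$\int^\infty \varphi(t)e^{-\varphi(t)^2/2}\,\frac{dt}{t} \tag{1.1}$$

converges or diverges. Erdős [12] and Feller [13] found the corresponding tests for random walks with finite variance; see also [3].

Doney [11] used the Wiener–Hopf factorization to trap an arbitrary Lévy process between two random walks with independent random starting points. His purpose was to carry over results of this kind, such as laws of the iterated logarithm and criteria for crossing power-law boundaries. But a transfer can only deliver what is known for walks, and without a second moment that is much less than (1.1).

Exact tests are available for stable processes [8, 19], for some other regular classes [23], and for boundaries with $f(t)/t$ increasing [9]. For straight lines there is the criterion of Spitzer [24] and Rogozin (see [6], Theorem VI.12). The general results for curved concave boundaries, such as [7, 15, 16, 22], concern the value of $\limsup X_t/f(t)$, so they do not distinguish $f$ from $(1+o(1))f$. To my knowledge, no exact test for such boundaries has been found that applies to every distribution. The purpose of this paper is to give one.

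Throughout, $X$ is a real Lévy process or random walk which starts at 0 and is not deterministic, and

$$f:[0,\infty)\to\mathbb R \text{ is continuous and concave, with } f(0)\ge0 .$$

We write $f'$ for the right derivative. For a walk, time is integer valued, $f$ is linear between consecutive integers, and $\int dt$ means a sum over $t\ge1$.

For $q>0$ let $\zeta$ be an independent exponential or geometric time with $P(\zeta\ge t)=e^{-qt}$. For $s\in\mathbb R$ let $G=G(s)$ be the first time at which

$$M=\sup_{0\le v\le\zeta}(X_v-sv)$$

is attained, by the process or by its left limit, and put $H=H(s)=M+sG$. The law of $(G,H)$ is a Wiener–Hopf factor, and it is given in terms of the marginals of $X$ by

$$Ee^{-\alpha G+i\beta H}=\exp\int_0^\infty e^{-qu}\,E\big[e^{-\alpha u+i\beta X_u}-1;\ X_u>su\big]\,\frac{du}{u}. \tag{1.2}$$

We use the space–time point $(G,H)$ as the starting point of an independent copy $\tilde X$ of $X$. Taking $s=f'(t)$ and $q=1/t$, define

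$$Q(t)=P\big(G<t,\ \ \tilde X_{t-G}>s(t-G),\ \ H+\tilde X_{t-G}>f(t)\big). \tag{1.3}$$

Thus $Q(t)$ involves the boundary only through its tangent at $t$.

THEOREM 1.1. (i) *Almost surely, $\limsup_{t\to\infty}(X_t-f(t))$ equals $-\infty$ or $+\infty$ according as*

$$\int_1^\infty Q(t)\,\frac{dt}{t}$$

*converges or diverges.*

(ii) *If $X$ is a Lévy process, the probability that $X_t>f(t)$ for arbitrarily small $t>0$ is $0$ or $1$ according as $\int_0^1Q(t)\,dt/t$ converges or diverges.*

The test has a quantitative form, whose constants depend on neither $X$ nor $f$.

THEOREM 1.2. *There is an absolute constant $c>0$ such that, with $I=\int_0^\infty Q(t)\,dt/t$,*

$$c\min(1,I)\ \le\ P\big(X_t>f(t)\text{ for some }t\big)\ \le\ e\,I. \tag{1.4}$$

Often one knows only the tail probability at the boundary,

$$\pi(t)=P(X_t>f(t)).$$

This already decides the question up to a logarithm.

COROLLARY 1.3. *For every $t$,*

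$$Q(t)\le\pi(t)\big(3+\log(1/\pi(t))\big). \tag{1.5}$$

*Hence, as $t\to\infty$, or as $t\downarrow0$ for a Lévy process, almost surely*

$$\int\pi(t)\log\frac{e}{\pi(t)}\,\frac{dt}{t}<\infty\quad\Longrightarrow\quad X_t\le f(t)\text{ eventually}, \tag{1.6}$$

$$\int\pi(t)\,\frac{dt}{t}=\infty\quad\Longrightarrow\quad X_t>f(t)\text{ infinitely often}. \tag{1.7}$$

When there are no upward jumps, the exact test has a closed form.

COROLLARY 1.4. *Let $X$ be a Lévy process with no positive jumps, and let $\psi(\lambda)=\log Ee^{\lambda X_1}$. Let $\Phi(t)$ be the positive root of $\psi(\lambda)-\lambda f'(t)=1/t$, with $\Phi(t)=0$ if there is none. Then $e^{-1}Q^*\le Q\le Q^*$, where*

$$Q^*(t)=\Phi(t)\,E\big[X_t-tf'(t);\ X_t>f(t)\big]. \tag{1.8}$$

*In particular, $Q^*$ may replace $Q$ in Theorems* 1.1 *and* 1.2.

REMARK 1.1. For Brownian motion, $\Phi=f'+\sqrt{f'^2+2/t}$. If $f=\sqrt t\,\varphi$ with $\varphi\to\infty$ and $t\varphi'/\varphi\to0$, then $Q^*$ is of order $\varphi e^{-\varphi^2/2}$, and we recover (1.1). In this case the integral in (1.6) is also equivalent to (1.1). For straight lines, the integral in (1.7) is that of Spitzer and Rogozin. So both criteria of Corollary 1.3 are exact in some cases, and Brownian motion is extremal among all Lévy processes. Results of the type (1.7) are known, see [5]; the new part of the corollary is (1.5)–(1.6).

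REMARK 1.2. For a walk, (2.4) and (2.5) below show that the test can be written

$$\sum_n P\big(G=n,\ X_n>f(n)\big)<\infty,$$

where $G$ is computed with $s=f(n+1)-f(n)$ and $q=1/n$.

REMARK 1.3. Theorem 1.3 of [11] says when $X_t\to\infty$ in probability. Theorem 1.1, applied to $-X$, gives the almost sure rate in the convex range: for any convex $b$, it decides whether $X_t\ge b(t)$ eventually. Applying it to both $X$ and $-X$ gives the test for $|X_t|>f(t)$. The condition $f(0)\ge0$ is no restriction at infinity, since by (i) adding a constant to $f$ does not change the answer.

REMARK 1.4. Some condition on $f$ is unavoidable, because in continuous time an integral does not detect changes of $f$ on a null set. The test is explicit in the marginals of $X$, through (1.2). I do not claim a general formula for $Q$ in terms of the Lévy triplet.

REMARK 1.5. Replacing a curve by its tangents is a classical approximation for Brownian motion; see [18]. The Poisson description of the concave majorant is due to [1, 14, 21], and it was used in [4] to study the growth of the convex minorant. The new step here is the second moment bound in Lemma 2.2. It shows that the points where a tangent, translated upwards, supports the path cannot form large clusters.

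**2. Proofs.** We write $c$ and $C$ for positive absolute constants.

Let $\Gamma$ be the least concave majorant of $X$ on $[0,\zeta]$. We use the following known fact. The function $\Gamma$ can be obtained by placing end to end, in order of decreasing slope $x/u$, the points $(u,x)$ of a Poisson process with intensity

$$\nu(du,dx)=e^{-qu}\,\frac{du}{u}\,P(X_u\in dx). \tag{2.1}$$

For Lévy processes this is proved in [21] when the marginals have no atoms, and in [14] in general. For walks see [1]; ties are handled by adding an independent Gaussian to each step and letting its variance tend to zero.

We call these points *faces*, and $u$ the *length* of the face. The sum of $u+|x|$ over all faces is finite. Since $G(s)$ is the first maximizer of $\Gamma(v)-sv$, and $H(s)=\Gamma(G(s))$, we have simultaneously for all $s$

$$(G(s),H(s))=\sum_{\text{faces with }x>su}(u,x). \tag{2.2}$$

We also use the Mecke formula ([17], Chapter 4). It says that the expectation of a sum over $k$-tuples of distinct faces is found by adding $k$ extra faces to the configuration and integrating them against $\nu^{\otimes k}$. With $k=1$ it gives, for $h\ge0$,

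$$E[G\,h(G,H)]=\int_0^\infty e^{-qu}\,E\big[h(G+u,H+\tilde X_u);\ \tilde X_u>su\big]\,du. \tag{2.3}$$

In particular, the law of $G$ on $(0,\infty)$ has a density with respect to $dt$ which is at most $1/t$. The same argument shows this for $G(s_2)-G(s_1)$ when $s_1>s_2$.

For general $q$, and $s=f'(t)$, put

$$Q_q(t)=E\big[e^{-q(t-G)};\ G<t,\ \tilde X_{t-G}>s(t-G),\ H+\tilde X_{t-G}>f(t)\big].$$

If $f'=s$ on a set $A$ of positive times, then (2.3) gives

$$P\big(G(s)\in A,\ H(s)>f(G(s))\big)=\int_AQ_q(t)\,\frac{dt}{t}. \tag{2.4}$$

Next we compare different values of $q$. If $q_1<q_2$, then by (1.2) the law of $(G,H)$ for $q_2$ has density $\theta^{-1}e^{-(q_2-q_1)G}$ with respect to its law for $q_1$, where $\theta$ is a normalizing constant. Since $0\le G\le\zeta$, we have $q_1/q_2\le\theta\le1$. Therefore

$$e^{q_2t}Q_{q_2}(t)=\theta^{-1}e^{q_1t}Q_{q_1}(t).$$

As $e^{-1}Q(t)\le Q_{1/t}(t)\le Q(t)$, it follows that

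$$\min(1,qt)\,e^{-qt}\,Q(t)\ \le\ Q_q(t)\ \le\ \max(1,qt)\,e^{1-qt}\,Q(t)\ \le\ e\,Q(t). \tag{2.5}$$

The first lemma is deterministic. As always, $dt$ is either Lebesgue or counting measure.

LEMMA 2.1. *Let $J$ be a bounded interval of times. Suppose that $0\le a(t_1,t_2)\le1/(t_2-t_1)$ for $t_1<t_2$ in $J$, and that*

$$\iint_{0<t_2-t_1\le U}a(t_1,t_2)\,dt_1\,dt_2\le2U\qquad\text{for all }U>0. \tag{2.6}$$

*Then for every integrable $r\ge0$ on $J$,*

$$\iint_{t_1<t_2}\min\Big(r(t_1)\,a(t_1,t_2),\ \frac{r(t_2)}{t_2-t_1}\Big)\,dt_1\,dt_2\le C\int_Jr(t)\,dt.$$

PROOF. For $k\in\mathbb Z$ let $A_k=\{2^{k-1}<r\le2^k\}$, let $\alpha_k$ be its measure, and put $R_k=2^k\alpha_k$. Fix $k$ and $l$ with $m=\sqrt{\alpha_k\alpha_l}>0$, and write $j=|k-l|$. We bound the part of the integral where $t_1\in A_k$ and $t_2\in A_l$.

If $k\le l$, the integrand is at most $2^ka$. Use (2.6) where $t_2-t_1\le m$, and $a\le1/m$ elsewhere. This gives the bound $3\cdot2^km$.

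If $k>l$, split the region into three parts.

- Where $t_2-t_1\le2^{-j}m$, the integrand is at most $2^ka$, and (2.6) gives $2\cdot2^lm$.
- Where $2^{-j}m<t_2-t_1\le m$, the integrand is at most $2^l/(t_2-t_1)$. Its integral in either variable is at most $(1+j)2^l$, so this part is at most $(1+j)2^l\min(\alpha_k,\alpha_l)\le(1+j)2^lm$.
- Where $t_2-t_1>m$, the integrand is at most $2^l/m$, which gives $2^lm$.

In both cases the total is at most

$$(4+j)\,2^{\min(k,l)}m=(4+j)\,2^{-j/2}\sqrt{R_kR_l}.$$

Sum over $k$ and $l$, using $2\sqrt{R_kR_l}\le R_k+R_l$ and $\sum R_k\le2\int_J r$. $\square$

For $j\in\mathbb Z$, with $j\ge0$ in the case of a walk, define

$$B_j=\{X_t>f(t)\text{ for some }t\in[2^j,2^{j+1})\}.$$

LEMMA 2.2. *For all $q>0$ and all $j$,*

$$P\big(X_t>f(t)\text{ for some }t\le\zeta\big)\le\int_0^\infty Q_q(t)\,\frac{dt}{t}, \tag{2.7}$$

$$P(B_j)\ge c\int_{[2^j,2^{j+1})}Q(t)\,\frac{dt}{t}. \tag{2.8}$$

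PROOF. In Steps 1–4 we assume that $f$ is polygonal, with finitely many linear pieces in each bounded interval. This covers all walks. Call a time $t>0$ a *contact* if

$$G(f'(t))=t\qquad\text{and}\qquad H(f'(t))>f(t).$$

Each linear piece contains at most one contact. By (2.4), the expected number of contacts in a set $A$ is $\int_Ar(t)\,dt$, where $r(t)=Q_q(t)/t$.

*Step* 1: *the upper bound.* Suppose that $X$ exceeds $f$ by time $\zeta$, and let $t^*$ be the first maximizer of $\Gamma-f$. Then $\Gamma(t^*)>f(t^*)$, so $t^*>0$. Since $f$ lies below its tangent at $t^*$, the time $t^*$ is also the first maximizer of $\Gamma(v)-f'(t^*)v$. Hence $t^*$ is a contact, and (2.7) follows.

*Step* 2: *two bounds for pairs of contacts.* Let $J=[T,2T)$ with $T=2^j$, and take $q=1/T$. Let $p(dt_1,dt_2)$ be the mean measure of the pairs $t_1<t_2$ of contacts in $J$.

Consider two linear pieces with slopes $s_1>s_2$, and write $(G_i,H_i)=(G(s_i),H(s_i))$. By (2.2), the difference $D=G_2-G_1$ is independent of $(G_1,H_1)$. For $t_1$ in the first piece and $t_2$ in the second, let $a(t_1,t_2)$ be the density of $D$ at $t_2-t_1$. Put $a=0$ when $t_1$ and $t_2$ lie in the same piece. Then $a\le1/(t_2-t_1)$. Ignoring the condition on $H_2$, we get

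$$p(dt_1,dt_2)\le r(t_1)\,a(t_1,t_2)\,dt_1\,dt_2. \tag{2.9}$$

For the second bound we ignore the condition on $H_1$ instead. If $F$ is a Borel subset of the product of the two pieces, then

$$\int_Ft_1(t_2-t_1)\,p(dt_1,dt_2)\le E\big[G_1D;\ (G_1,G_2)\in F,\ H_2>f(G_2)\big].$$

Now $G_1D$ is the sum of $u_1u_2$ over all pairs of faces of which the first has slope greater than $s_1$ and the second has slope in $(s_2,s_1]$. Let $\hat X$ be a further independent copy of $X$. By the Mecke formula with $k=2$, the right-hand side equals

$$\begin{aligned}\iint e^{-q(u_1+u_2)}\,P\big(&(G_1+u_1,\ G_2+u_1+u_2)\in F,\ \ \tilde X_{u_1}>s_1u_1,\ \ s_2u_2<\hat X_{u_2}\le s_1u_2,\\ &H_2+\tilde X_{u_1}+\hat X_{u_2}>f(G_2+u_1+u_2)\big)\,du_1\,du_2 .\end{aligned}$$

We merge the two added faces. The two slope conditions imply that $\tilde X_{u_1}+\hat X_{u_2}>s_2(u_1+u_2)$, and this sum has the law of $X_{u_1+u_2}$. Given the original faces, substitute $t_1=G_1+u_1$ and $t_2=G_2+u_1+u_2$. This substitution preserves the measure, so the last display is at most $\int_FQ_q(t_2)\,dt_1\,dt_2$. Since $t_2\le2t_1$, we conclude that

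$$p(dt_1,dt_2)\le\frac{2\,r(t_2)}{t_2-t_1}\,dt_1\,dt_2. \tag{2.10}$$

*Step* 3: *verification of* (2.6). Fix $U>0$, and call a face *short* if its length is at most $U$. Put

$$z(t)=\sum_{\text{short faces with }x>f'(t)u}u\ -\ t .$$

The function $z$ is right-continuous. It decreases at unit speed, apart from upward jumps at the vertices of $f$.

By the definition of $a$, the left-hand side of (2.6) equals

$$E\int_J\#\big\{t_2\in J:\ 0<t_2-t_1\le U,\ \ G(f'(t_2))-G(f'(t_1))=t_2-t_1\big\}\,dt_1 .$$

For a pair counted here, every face with slope in $(f'(t_2),f'(t_1)]$ is short, so $z(t_1)=z(t_2)$. Let $V(y)$ be the number of $t\in J$ with $z(t)=y$. Then the expression above is at most

$$E\int\tfrac12V(y)(V(y)-1)\,dy,$$

where, for a walk, $y$ runs over the integers.

Divide each jump interval $(z(t-),z(t)]$ into half-open intervals, one for each face contributing to the jump and of the same length as that face. Let $K(y)$ be the total number of these intervals which contain $y$. Between two visits to $y$, the function $z$ must jump from below $y$ to $y$ or above. Hence $V\le1+K$, and

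$$\int\tfrac12V(V-1)\,dy\le\int K\,dy+\int\tfrac12K(K-1)\,dy\le\sum u+\sum\min(u_1,u_2).$$

Here the first sum is over short faces and the second is over unordered pairs of them. By (2.1), the expectation of the right-hand side is at most

$$\int_{u\le U}du+\int_{u_2\le U}\int_{u_1\le u_2}u_1\,\frac{du_1}{u_1}\,\frac{du_2}{u_2}\le2U .$$

This proves (2.6).

*Step* 4: *the lower bound.* Let $N$ be the number of contacts in $J$. By (2.9), (2.10) and Lemma 2.1,

$$EN(N-1)\le C\int_Jr(t)\,dt=C\,EN .$$

Hence $P(N\ge1)\ge(EN)^2/EN^2\ge c\,EN$. (If $EN=0$ there is nothing to prove.)

At a contact, the process or its left limit is above $f$. In continuous time, $T$ itself is almost surely not a contact. So $N\ge1$ implies $B_j$ almost surely, and

$$P(B_j)\ge c\int_JQ_q(t)\,\frac{dt}{t}. \tag{2.11}$$

By (2.5), $Q_q\ge e^{-2}Q$ on $J$, which gives (2.8).

*Step* 5: *general boundaries in continuous time.* Fix $q$ and $\delta>0$. Let $g_k$ be the linear interpolation of $f+\delta$ on the grid of mesh $2^{-k}$. Then $g_k$ is concave and polygonal, $g_k\le f+\delta$, and $g_k\to f+\delta$ locally uniformly. Showing the boundary in square brackets, we claim that for almost every $t$

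$$Q_q[f+\delta](t)\le\liminf_kQ_q[g_k](t)\le\limsup_kQ_q[g_k](t)\le Q_q[f](t). \tag{2.12}$$

Only countably many slopes $s$ have $\nu\{x=su\}>0$, and each set $\{f'=s\}$ is an interval, possibly degenerate. So for almost every $t$ one of two things happens. Either $f$ is linear near $t$, and (2.12) is immediate, or $g_k'(t)\to s=f'(t)$ and $\nu\{x=su\}=0$.

In the second case, (2.2) shows that $(G(g_k'(t)),H(g_k'(t)))\to(G,H)$ almost surely. Also $P(G=t)=0$, and on $\{G<t\}$ the path $\tilde X$ is almost surely continuous at $t-G$. Fatou's lemma gives the first inequality in (2.12).

For the last inequality, it remains to check that the event

$$\{G<t,\ \ \tilde X_{t-G}=s(t-G),\ \ H+\tilde X_{t-G}\ge f(t)+\delta\}$$

has probability zero. It cannot occur when $G=0$, because then $H=0$, while $f(t)\ge st$. On $\{G>0\}$ it is null, because $G$ has a density there and $P(X_u=su)=0$ for almost every $u$. This proves (2.12).

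For large $k$ we have $g_k\ge f$ on $J$. Apply (2.11) to $g_k$, let $k\to\infty$ using Fatou's lemma, and then let $\delta\downarrow0$. This gives (2.11) for $f$, and hence (2.8).

Finally, if $X$ exceeds $f+\delta$ by time $\zeta$, then Step 1 produces a contact for $g_k$ in $(0,\zeta]$. For small $\varepsilon$ and large $k$, a contact before time $\varepsilon$ requires $\sup_{v\le\varepsilon}X_v>\delta/2$. So the probability that $X$ exceeds $f+\delta$ by time $\zeta$ is at most

$$P\Big(\sup_{v\le\varepsilon}X_v>\delta/2\Big)+P(\zeta>1/\varepsilon)+\int_\varepsilon^{1/\varepsilon}Q_q[g_k](t)\,\frac{dt}{t}.$$

Let $k\to\infty$, using (2.12) and the bound $Q_q\le1$. Then let $\varepsilon\downarrow0$, and finally $\delta\downarrow0$. This gives (2.7). $\square$

The next lemma links the blocks. Its proof is the averaging argument behind the maximal correlation bound for partial sums in [10].

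LEMMA 2.3. *If $Z$ is the sum of $\mathbf 1_{B_j}$ over a finite set of indices, then $\operatorname{Var}Z\le8\,EZ$.*

PROOF. Let $i<j$, and cut $[0,2^j]$ into $n=2^{j-i-1}$ intervals of length $2^{i+1}$. The event $B_i$ is determined by the increments on the first interval. Let $W$ be the average of the $n$ independent copies of $\mathbf 1_{B_i}$ formed from the increments on the $n$ intervals.

The event $B_j$ depends on the path up to time $2^j$ only through $X_{2^j}$, so it is unchanged when the intervals are permuted. Therefore

$$\operatorname{Cov}(\mathbf 1_{B_i},\mathbf 1_{B_j})=\operatorname{Cov}(W,\mathbf 1_{B_j})\le2^{-(j-i-1)/2}\sqrt{P(B_i)P(B_j)} .$$

Summing gives $\operatorname{Var}Z\le\big(1+2/(1-2^{-1/2})\big)EZ\le8\,EZ$. $\square$

PROOF OF THEOREM 1.2. By (2.7) and (2.5), the probability of crossing by time $\zeta$ is at most $eI$. Letting $q\downarrow0$ gives the upper bound.

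For $Z$ as in Lemma 2.3, we have $P(Z>0)\ge EZ/(EZ+8)$. Let the set of indices increase to the set of all $j$. By (2.8), the limit of $EZ$ is at least $cI$, and the lower bound follows. $\square$

PROOF OF THEOREM 1.1. If either integral diverges, then by (2.8) so does the corresponding half of the series $\sum P(B_j)$. Lemma 2.3 and Chebyshev's inequality then show that, almost surely, infinitely many of those $B_j$ occur.

Suppose that $\int_0^1Q(t)\,dt/t<\infty$. By (2.7) and (2.5), the probability of crossing at arbitrarily small times is at most

$$\int_0^\infty\max(1,qt)\,e^{1-qt}\,Q(t)\,\frac{dt}{t}$$

for every $q$. This tends to 0 as $q\to\infty$, by dominated convergence on $(0,1]$ and the bound $Q\le1$ on $(1,\infty)$. So (ii) is proved.

For (i), put $L=\limsup_{t\to\infty}(X_t-f(t))$. By the Hewitt–Savage law, $L$ is almost surely constant. Also $L=X_1+L'$, where $L'$ is independent of $X_1$. If $L$ were finite, $X_1$ would be independent of itself, and $X$ would be deterministic. So $L=\pm\infty$. In the divergent case we have shown that $L\ge0$, and hence $L=+\infty$.

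In the convergent case, consider the boundaries $f+b$ with $b\ge2+\max_{[0,1]}|f|$. For each $t$, the quantity $Q[f+b](t)$ decreases to 0 as $b\to\infty$. For $t\ge1$ it is at most $Q(t)$. For $t<1$, in continuous time, it is at most

$$2P\Big(\sup_{v\le t}X_v>1\Big)=O(t).$$

By dominated convergence and Theorem 1.2, $P(\sup_t(X_t-f(t))>b)\to0$ as $b\to\infty$. Thus $L<\infty$, and so $L=-\infty$. $\square$

PROOF OF COROLLARY 1.3. We first prove (1.5) for a walk. The argument, which weights the marginal law by the number of ladder times, is close to the identity of [2].

Fix $t$, and take $s=f'(t)$ and $q=1/t$. Call $v\ge0$ a *record* if $X_v-sv>X_k-sk$ for all $0\le k<v$, and put $\kappa=P(G=0)>0$. By the Markov property and the lack of memory of $\zeta$,

$$P(G=v,\ H\in dx)=\kappa\,e^{-qv}\,P(v\text{ is a record},\ X_v\in dx).$$

On the right-hand side, the increments of $X$ after time $v$ can play the part of $\tilde X$. So if $R$ is the number of records in $[0,t]$, then

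$$Q(t)\le E\big[\kappa R;\ X_t>f(t)\big].$$

The number of records in $[0,\zeta]$ exceeds $k$ with probability $(1-\kappa)^k$, and $P(\zeta\ge t)=1/e$. It follows that $P(\kappa R>x)\le e^{2-x}$. Hence

$$Q(t)\le\int_0^\infty\min\big(\pi(t),e^{2-x}\big)\,dx=\pi(t)\big(3+\log(1/\pi(t))\big).$$

This argument is valid for any slope and any level.

For a Lévy process, apply it at step $n$ to the skeleton of mesh $t/n$, killed at $\lfloor n\zeta/t\rfloor$. The value of $\pi(t)$ is unchanged. The point corresponding to $(G,H)$ for the skeleton, in the original time scale, converges almost surely to $(G,H)$. This is clear when $X_v-sv$ is compound Poisson, and otherwise it holds because the time of the supremum is almost surely unique ([6], Chapter VI). The inequalities in (1.3) are strict, so Fatou's lemma gives (1.5).

Now (1.6) follows from Theorem 1.1. For (1.7), note that $P(B_j)\ge\int_{[2^j,2^{j+1})}\pi(t)\,dt/t$, and apply Lemma 2.3. $\square$

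PROOF OF COROLLARY 1.4. Fix $s$ and $q$, and put $Y_v=X_v-sv$ and $\tilde Y_v=\tilde X_v-sv$. If $Y$ is nonincreasing, both sides of the claimed comparison vanish.

Otherwise, let $\Phi$ be the positive root of $\psi(\lambda)-s\lambda=q$. Then $M$ is exponential with parameter $\Phi$, and $G$ is the first passage time of $Y$ at the level $M$. With Kendall's identity ([6], Chapter VII), this gives

$$t\,P(G\in dt,\ M\in dm)=\Phi\,e^{-qt}\,m\,P(Y_t\in dm)\,dt,\qquad t,m>0 .$$

Comparing with (2.3), we find that for almost every $t$, as measures in $m>0$,

$$E\big[e^{-q(t-G)};\ G<t,\ \tilde Y_{t-G}>0,\ M+\tilde Y_{t-G}\in dm\big]=\Phi\,e^{-qt}\,m\,P(Y_t\in dm). \tag{2.13}$$

The Laplace transforms in $m$ of both sides are continuous in $t$. For the left-hand side this holds because $G$ has a density, so that the transform is the convolution of an integrable function with a bounded one. Hence (2.13) holds for every $t$.

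Now take $s=f'(t)$ and $q=1/t$, and integrate over $m>f(t)-tf'(t)$, which is nonnegative. We obtain $Q_{1/t}(t)=e^{-1}Q^*(t)$. Since $e^{-1}Q(t)\le Q_{1/t}(t)\le Q(t)$, the corollary follows. $\square$
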